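\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fe}{\mathfrak e}
\newcommand{\cs}{\mathsf c}
\newcommand{\tom}{\widetilde\omega}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Hydrodynamic limit for Riemann data]{Hydrodynamic Limit of the Boltzmann Equation for Riemann Data:\\ All Wave Patterns and the Optimal Rate}
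\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{76P05, 35Q20, 35L67}
\keywords{Boltzmann equation, Hydrodynamic limit, Riemann problem, Initial layer, Shock}

\begin{document}

\begin{abstract}
We prove the compressible Euler limit of the one-dimensional hard-sphere Boltzmann equation for every Riemann problem of small amplitude with no jump in the tangential velocity. The initial datum may be the discontinuous piecewise Maxwellian itself, or a small measurable perturbation of it. Every combination of shocks, rarefactions and a contact discontinuity is allowed. The solution is global, and at each time $t$ its squared $L^2$ distance to the Euler Maxwellian is at most $C(\kappa+\sqrt{\kappa t})$, where $\kappa$ is the Knudsen number. A matching lower bound holds whenever a contact discontinuity is present. For Riemann data the convergence is also uniform away from the discontinuities. This extends a theorem of Choe, Kang and Kim, which treats two wave patterns and smooth well-prepared data in a time-integrated norm. The proof derives a uniformly parabolic system for a band-limited fluid variable and applies the $a$-contraction method to it. No derivative of the distribution function is estimated. As an application, we justify the limit through the head-on collision of two shocks.
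\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem and the main theorem}

A rarefied gas is described by a density $f(t,x,\xi)$ in phase space, and a compressible fluid by five fields. Relating the two descriptions is part of Hilbert's sixth problem. For plane flows of hard spheres the kinetic model is
\begin{equation}\label{eq:B}
f_t+\xi_1f_x=\frac1\kappa Q(f,f),\qquad x\in\R,\quad \xi\in\R^3,
\end{equation}
where $\kappa>0$ is the Knudsen number. As $\kappa\to0$, collisions should drive $f$ to a local Maxwellian $M[U]$ whose parameters solve
\begin{equation}\label{eq:E}
\begin{gathered}
\rho_t+(\rho u_1)_x=0,\qquad (\rho u)_t+\bigl(\rho u_1u+(p,0,0)\bigr)_x=0,\\
(\rho E)_t+(\rho u_1E+pu_1)_x=0,\qquad p=\rho\theta,\quad E=\tfrac32\theta+\tfrac12|u|^2.
\end{gathered}
\end{equation}
For smooth Euler flows this was justified by Nishida \cite{Ni} and Caflisch \cite{Ca}. For flows with jumps the basic test is the Riemann problem, whose kinetic form is
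\begin{equation}\label{eq:RD}
f(0,x,\xi)=M[U_-](\xi)\quad(x<0),\qquad f(0,x,\xi)=M[U_+](\xi)\quad(x>0).
\end{equation}
The solution contains an initial layer, shock layers of width $\kappa$, a contact layer of width $\sqrt{\kappa t}$ and rarefaction fans, all issuing from one point.

Weak Boltzmann shock profiles were constructed by Caflisch and Nicolaenko \cite{CN}; see also Liu and Yu \cite{LY} and M\'etivier and Zumbrun \cite{MZ}. Yu \cite{Yu05} proved the limit toward flows with noninteracting shocks by a generalized Hilbert expansion. In \cite{Yu14} he treated the datum \eqref{eq:RD} when $U_\pm$ are joined by a single weak shock.

For composite waves, the results known to us require smooth prepared data. Huang, Wang and Yang \cite{HWY} treated two rarefactions and a contact discontinuity. Huang, Wang, Wang and Yang \cite{HWWY} constructed smooth solutions converging to a rarefaction--contact--shock pattern away from $t=0$ and from the jumps. They explicitly left aside the interaction of the waves with the initial layer. For the Navier--Stokes equations, discontinuous Riemann data were studied in \cite{HL,HJW}.

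Another line of work uses the $a$-contraction method of Kang and Vasseur \cite{KV17,KV}. It gave the time-asymptotic stability of a rarefaction--contact--shock wave for the Navier--Stokes--Fourier system \cite{KVW}, and then for the Boltzmann equation in the work of Wang and Yu \cite{WY}. The result closest to ours is that of Choe, Kang and Kim \cite{CKK}. For the patterns shock--contact--shock and rarefaction--contact--shock they prove, in Lagrangian coordinates, that
\[
\int_0^T\!\!\iint|f^\kappa-M[U^E]|^2=O(\kappa^{1/2}),
\]
where $U^E$ is the Riemann solution. Their data are smooth, with two derivatives small on the scale $\kappa$. This excludes \eqref{eq:RD}.

We remove the regularity assumption and the restriction on the pattern, and we determine the size of the error at every time.

\begin{theorem}[Informal statement of Theorem \ref{thm:main}]
Let $U_\pm$ be close and have the same tangential velocity, and let $U^E$ be the Riemann solution, whatever its pattern. For the datum \eqref{eq:RD}, and for its small measurable perturbations, \eqref{eq:B} has a global nonnegative solution, and
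\[
c\,\delta_2^2\sqrt{\kappa t}-C\kappa\le\|f^\kappa(t)-M[U^E(t)]\|_{L^2}^2\le C(\kappa+\sqrt{\kappa t})\qquad\text{for all }t\ge0.
\]
Here $\delta_2$ is the strength of the contact discontinuity. For the datum \eqref{eq:RD}, the convergence is uniform away from $t=0$ and from the jumps of $U^E$.
\end{theorem}

Since no preparation is needed, the theorem can be restarted when two shocks meet. Theorem \ref{thm:coll} uses this to pass to the limit through a head-on collision. Limits with interacting shocks are known for the Navier--Stokes equations \cite{HWWY2,LWW}; we know of none for \eqref{eq:B}.

\subsection{Main difficulties and strategy}

Jumps in the datum are carried along the particle paths $x-\xi_1t=\mathrm{const}$. They are damped but never smoothed, so the differentiated energy estimates of \cite{WY,CKK} are unavailable. Yet $a$-contraction needs the dissipation of a derivative, and with a sufficiently good constant.

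We obtain it from a new fluid variable $\phi$. It is the low-frequency part of the moments of the perturbation, plus a first-order correction. The correction uses one finite-rank operator $K$, which does three things. It performs the first Chapman--Enskog step. It replaces the degenerate Navier--Stokes viscosity by a positive definite matrix that is diagonal in the characteristic families. It is also a compensator for the high frequencies. The last two ideas go back to Kawashima \cite{Ka87,Ka90}, and the use of a single global Maxwellian with a finite-rank compensator follows \cite{MZ}. The outcome is a uniformly parabolic system for $\phi$, with a remainder that is small in $L^2_{t,x}$ compared with the dissipation.

To this system we apply $a$-contraction as in \cite{KV,KVW}; see \cite{KMV} for general parabolic systems. Because the viscosity is diagonal, the two shocks draw on different components of the dissipation, and no cutoff between them is needed. The contact wave is handled by a variant of the weighted estimate of Huang, Li and Matsumura \cite{HLM}. That estimate needs the mass coordinate, while the Fourier analysis needs the Eulerian one. We therefore keep the equation Eulerian and compose the wave profiles with the mass coordinate of the unknown solution. This coordinate is only Lipschitz, which suffices for a first-order equation. Finally, a pointwise bound follows from the $L^2$ bound by iterating Duhamel's formula, as in Guo's $L^2$--$L^\infty$ method \cite{Guo}.

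Section \ref{sec:2} states the theorem, and Section \ref{sec:3} constructs $K$ and the wave profiles. The a priori estimate is formulated in Section \ref{sec:4}, and Section \ref{sec:5} deduces the theorem from it. Sections \ref{sec:6}--\ref{sec:8} prove the a priori estimate. Section \ref{sec:9} treats colliding shocks. The Appendix contains the local theory, the pointwise bound and the analysis of the shock profile.

\section{Statement of the main result}\label{sec:2}

\subsection{Euler waves and Maxwellians}
A state is recorded by its conserved quantities $U=(\rho,\rho u,\rho E)$. We write $v=1/\rho$, $m=\rho u_1$ and
\[
M[U]=\rho\,(2\pi\theta)^{-3/2}e^{-|\xi-u|^2/2\theta}.
\]
The bilinear hard-sphere operator $Q$ is taken in its symmetric form. Fix $U_+$ with $\rho_+,\theta_+>0$, and put
\[
M_\#=M[U_+],\qquad |F|_\#^2=\int_{\R^3}\frac{F^2}{M_\#}\,d\xi .
\]
Let $U_-$ have the same $u_2,u_3$ as $U_+$, and let $\delta=|U_--U_+|$ be small. The Lax solution $U^E$ of \eqref{eq:E} with the Riemann datum $U_0^E$ passes through the states $U_-,U_*,U^*,U_+$. Its second wave is a contact discontinuity. Each of the other two is a shock or a rarefaction. The jumps $\delta_1,\delta_2,\delta_3$ of $U$ across the three waves are at most $C\delta$, and any of them may vanish.

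The mass coordinate of a flow is the function $y(t,x)$ with $y_x=\rho$, $y_t=-m$, $y(0,0)=0$.

\subsection{Admissible initial data}
We consider measurable $f_0^\kappa\ge0$ such that
\begin{equation}\label{eq:data}
\int_{\R^3}\esssup_{x\in\R}\frac{|f_0^\kappa-M[U_0^E]|^2}{M_\#}\,d\xi+\frac1\kappa\int_\R\bigl|f_0^\kappa-M[U_0^E]\bigr|_\#^2\,dx\le\eps_1^2 .
\end{equation}
The datum \eqref{eq:RD} satisfies this with $\eps_1=0$. Solutions are understood in the mild sense, that is, in integral form along characteristics.

\subsection{Statement of the main theorem}

\begin{theorem}\label{thm:main}
There are $\delta_0,\eps_0,c,C>0$, depending only on $U_+$, with the following property. Let $\delta\le\delta_0$, $\eps_1\le\eps_0$ and $\kappa>0$. Assume \eqref{eq:data}, and put $E_0=\eps_1^2+\delta^{2/3}$.
\begin{enumerate}
\item[(i)] Equation \eqref{eq:B} has a unique global solution $f^\kappa$ with datum $f_0^\kappa$ such that
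\[
\int_{\R^3}\esssup_{t\ge0,\,x\in\R}\frac{|f^\kappa-M_\#|^2}{M_\#}\,d\xi\le CE_0 .
\]
This solution is nonnegative.
\item[(ii)] For every $t\ge0$,
\begin{equation}\label{eq:rate}
c\,\delta_2^2\sqrt{\kappa t}-C\kappa\le\int_\R\bigl|f^\kappa-M[U^E]\bigr|_\#^2(t,x)\,dx\le CE_0\,\kappa+C\delta^{3/2}\sqrt{\kappa t}.
\end{equation}
The same bounds hold when $f^\kappa$ and $U^E$ are each written in their own mass coordinate.
\item[(iii)] Suppose that $f_0^\kappa(x,\xi)=f_0(x/\kappa,\xi)$ with $f_0$ fixed, as is the case for \eqref{eq:RD}. Let $\Sigma$ be the set of speeds of the jumps of $U^E$. For every $\eta>0$,
\[
\lim_{\kappa\to0}\ \esssup\Bigl\{\bigl|f^\kappa-M[U^E]\bigr|_\#(t,x):\ t\ge\eta,\ |x/t-s|\ge\eta\ \text{ for all }s\in\Sigma\Bigr\}=0 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The well-preparedness condition of \cite{CKK} gives $\|F\|_{L^2}^2+\kappa^2\|\partial_xf_0^\kappa\|_{L^2}^2\le\kappa\eps_1^2$ for $F=f_0^\kappa-M[U_0^E]$. The weight there is a Maxwellian colder than the flow, so it is stronger than ours. Apply $\sup|F|^2\le2\|F\|_{L^2_x}\|F_x\|_{L^2_x}$ on each half-line, for each $\xi$. This gives \eqref{eq:data} with $C\eps_1$ in place of $\eps_1$. Integrating \eqref{eq:rate} in time then recovers the $O(\kappa^{1/2})$ bound of \cite{CKK} and shows that its exponent is optimal when $\delta_2>0$.

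As in \cite{CKK}, the waves are weak, the tangential velocity does not jump, and the initial error is $O(\sqrt\kappa)$ in $L^2$. We claim no rate in \textup{(iii)}.
\end{remark}

\section{Preliminaries on the Boltzmann equation and wave profiles}\label{sec:3}

\subsection{Macro--micro decomposition around one Maxwellian}
By Galilean invariance and a choice of units, $U_+$ has $(v,u,\theta)=(1,0,1)$. Replacing $f^\kappa(t,x,\xi)$ by $f^\kappa(\kappa t,\kappa x,\xi)$, we take $\kappa=1$. This leaves $U^E$ unchanged. With $f=M_\#+M_\#^{1/2}h$, equation \eqref{eq:B} becomes
\begin{equation}\label{eq:h}
h_t+\xi_1h_x+Lh=\Gamma(h,h),
\end{equation}
where $\Gamma(h,h')=M_\#^{-1/2}Q(M_\#^{1/2}h,M_\#^{1/2}h')$ and $L=-2\Gamma(M_\#^{1/2},\cdot)$. The collision frequency is $\nu\sim1+|\xi|$.

Let $\ip\cdot\cdot$ and $|\cdot|_2$ be the inner product and norm of $L^2_\xi$. Put $|h|_\nu=|\nu^{1/2}h|_2$ and $|h|_{1/\nu}=|\nu^{-1/2}h|_2$. The $L^2_x$ norms of these three quantities are written $\|h\|$, $\|h\|_\nu$, $\|h\|_{1/\nu}$. We also use
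\[
\|h\|_*=\Bigl|\esssup_x|h|\Bigr|_2,\qquad \|h\|_{*,T}=\Bigl|\esssup_{t\le T,\,x}|h|\Bigr|_2,\qquad \|h\|_{\rm ul}^2=\sup_{x_0}\int_{x_0}^{x_0+1}|h|_2^2\,dx .
\]
Let $P$ be the orthogonal projection onto the five-dimensional space $\fN=\ker L$, and let $P^\perp=I-P$. We have $P\Gamma=0$ and (see Appendix \ref{app:coll})
\begin{equation}\label{eq:coer}
\ip{Lh}{h}\ge c|P^\perp h|_\nu^2,\qquad |\Gamma(h,h')|_{1/\nu}\le C\bigl(|h|_\nu|h'|_2+|h|_2|h'|_\nu\bigr).
\end{equation}

The vector $Ph$ is an affine function of the conserved moments of $f$. We therefore regard states as elements of $\fN$, with $U_+=0$. The map $\cM(U)=M_\#^{-1/2}(M[U]-M_\#)$ is smooth near $0$ in the norm $|\cdot|_\nu$, and
\[
P\cM(U)=U,\qquad \cM'(0)=I,\qquad L\cM(U)=\Gamma(\cM(U),\cM(U)).
\]
System \eqref{eq:E} reads $U_t+F(U)_x=0$ with $F(U)=P\xi_1\cM(U)$.

In a mass coordinate $y$, a dot denotes the time derivative at fixed $y$. Define
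\[
\fe(U)=\dot U+(\rho F'(U)-m)U_y,\qquad \cK(H)=\dot H+(\xi_1\rho-m)H_y+LH-\Gamma(H,H),
\]
where $\rho,m$ are those of $U$ and of $PH$, respectively. The equation $\fe(U)=0$ is the Lagrangian Euler system
\begin{equation}\label{eq:LE}
\dot v=u_{1y},\qquad \dot u_1=-p_y,\qquad \dot u_2=\dot u_3=0,\qquad \tfrac32\dot\theta=-pu_{1y},
\end{equation}
with sound speed $\cs=\sqrt{5p/3v}$. Put $L_U=L-2\Gamma(\cM(U),\cdot)$. If $H=\cM(U)+G$ and $PG=0$, then
\begin{equation}\label{eq:KH}
\cK(H)=\dot H+(\xi_1\rho-m)H_y+L_UG-\Gamma(G,G),\qquad P\cK(H)=\fe(U)+\rho P\xi_1G_y .
\end{equation}

By \eqref{eq:coer}, for small $U$ the operator $L_U$ is an isomorphism from $(\fN^\perp,|\cdot|_\nu)$ onto $(\fN^\perp,|\cdot|_{1/\nu})$, and it depends smoothly on $U$. The Chapman--Enskog term of a smooth field $U(t,y)$ is
\begin{equation}\label{eq:CE}
G=-\rho\,L_U^{-1}\bigl(I-\cM'(U)P\bigr)\bigl(\xi_1\cM'(U)U_y\bigr).
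\end{equation}
With this choice,
\begin{equation}\label{eq:KCE}
\cK(\cM(U)+G)=\cM'(U)\fe(U)+\dot G+(\xi_1\rho-m)G_y-\Gamma(G,G).
\end{equation}
Moreover $P\cK(\cM(U)+G)=0$ is then the Navier--Stokes system \cite{KMN}. For $u_2=u_3=0$ it reads
\begin{equation}\label{eq:NS}
\dot v=u_{1y},\qquad \dot u_1+p_y=\tfrac43\Bigl(\frac{\mu u_{1y}}v\Bigr)_y,\qquad \tfrac32\dot\theta+pu_{1y}=\Bigl(\frac{\alpha_{\rm th}\theta_y}v\Bigr)_y+\tfrac43\frac{\mu u_{1y}^2}v,
\end{equation}
where $\mu(\theta)$ and $\alpha_{\rm th}(\theta)$ are smooth and positive.

\subsection{A compensating operator}
The symmetric operator $A=F'(0)=P\xi_1|_\fN$ has the eigenvalues $\lambda_1=-\cs_0$, $\lambda_2=0$ (triple) and $\lambda_3=\cs_0$, where $\cs_0=\sqrt{5/3}$. Let $\Pi_j$ be its spectral projections. In terms of differentials at $U=0$, the norm on $\fN$ is $(dv^2+|du|^2+\frac32d\theta^2)^{1/2}$. The unit acoustic eigenvectors $e_1,e_3$ are given by
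\begin{equation}\label{eq:ej}
(dv,du_1,d\theta)(e_j)=\Bigl(\mp\sqrt{3/10},\ 1/\sqrt2,\ \pm\sqrt{2/15}\Bigr),\qquad du_2(e_j)=du_3(e_j)=0 .
\end{equation}
Here and below the upper sign refers to $j=3$ and the lower sign to $j=1$. For both values of $j$,
\[
\gamma:=\ip{F''(0)(e_j,e_j)}{e_j}=d\bigl(u_1\pm\sqrt{5\theta/3}\bigr)(e_j)=\frac{2\sqrt2}3 .
\]
Put
\[
\mathsf B=P\xi_1L^{-1}P^\perp,\qquad D_0=\mathsf B\xi_1|_\fN,\qquad D=\sum_j\Pi_jD_0\Pi_j,\qquad d_j=\ip{De_j}{e_j}.
\]

\begin{lemma}\label{lem:K}
The operator $D$ is symmetric and positive definite on $\fN$. There is a linear operator $K$ with values in $\fN$ such that $|Kh|\le C|h|_{1/\nu}$, $|K\xi_1h|\le C|h|_2$, and
\[
KL=-P\xi_1P^\perp,\qquad \mathsf T:=AK-K\xi_1\ \text{ coincides with $D$ on }\fN .
\]
\end{lemma}

\begin{proof}
We have $\ip{D_0e}{e'}=\ip{L^{-1}P^\perp\xi_1e}{P^\perp\xi_1e'}$, so $D_0$ is symmetric and nonnegative. Suppose $Ae=\lambda e$ and $\ip{D_0e}e=0$. Then $P^\perp\xi_1e=0$, so $\xi_1e=\lambda e$ and $e=0$. Hence $D>0$.

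Set
\[
\mathsf S=\sum_{i\ne j}\frac{\Pi_iD_0\Pi_j}{\lambda_j-\lambda_i},\qquad K=\mathsf SP-\mathsf B .
\]
Then $KL=-P\xi_1P^\perp$, and on $\fN$ we have $\mathsf T=A\mathsf S-\mathsf SA+D_0=D$. The components of $\mathsf Bh$ are $\ip hb$ with $b=L^{-1}P^\perp\xi_1e$, $e\in\fN$. Since $L-\nu$ is bounded on $L^2_\xi$, we have $\nu b\in L^2_\xi$. This gives the two bounds.
\end{proof}

\subsection{Wave profiles}
To the $j$th wave we attach a profile $H_j=\cM(U_j)+G_j$ with $PG_j=0$. We also attach majorants $\omega_j$ and $\tom_j$ for its first- and second-order terms. In each case
\begin{equation}\label{eq:maj}
\begin{gathered}
|\dot U_j|+|U_{j,y}|+|G_j|_\nu\le C\omega_j,\qquad |\dot G_j|_\nu+|G_{j,y}|_\nu+\omega_j^2\le C\tom_j,\\
\tom_j\le C\omega_j,\qquad \|\omega_j\|_{L^1\cap L^\infty}\le C\delta_j .
\end{gathered}
\end{equation}
If $\delta_j=0$, then $U_j$ is constant and $G_j=\omega_j=\tom_j=0$. Let
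\[
\varsigma(z)=(1+e^{-z})^{-1},\qquad \ell(t)=\min(\delta^2,1/t).
\]

\subsubsection*{Rarefaction wave}
We follow \cite{MN}. Let $w_-<w_+$ be the values of $\pm\cs$ at the two end states. Solve $\dot w+ww_y=0$ with $w(0,y)=w_0(y)=w_-+(w_+-w_-)\varsigma(\delta_jy)$. Let $U_j$ be the state on the rarefaction curve at which $\pm\cs=w$, and define $G_j$ by \eqref{eq:CE}. Then $\fe(U_j)=0$, and the velocity $u_1$ of $U_j$ increases with $y$. Put
\[
\omega_j=w_y,\qquad \tom_j=|w_{yy}|+w_y^2 .
\]
Along characteristics, $w_y=w_0'/(1+tw_0')$ and $w_{yy}=w_0''/(1+tw_0')^3$. Hence $0<w_y\le C\ell$ and $|w_{yy}|\le\delta_jw_y$. Also $w_y$ is unimodal, so $\|w_{yy}\|_{L^1}\le C\ell$. With \eqref{eq:KCE} this gives \eqref{eq:maj} and
\begin{equation}\label{eq:rar}
|\cK(H_j)|_{1/\nu}\le C\tom_j,\qquad \|\omega_j\|_{L^\infty}+\|\tom_j\|_{L^1\cap L^\infty}\le C\ell(t).
\end{equation}
For $y<w_-t$, the foot of the characteristic lies to the left of $y-w_-t$. Therefore $|w-w_-|+w_y/\delta_j\le C\delta_je^{-\delta_j|y-w_-t|}$ there, and likewise for $y>w_+t$. By $L^1$ contraction, $w$ stays at $L^1$ distance at most $C$ from the centered fan. Both are Lipschitz with constant $1/t$, so their difference is $O(t^{-1/2})$ uniformly.

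\subsubsection*{Viscous contact wave}
The equation $\frac52\dot\theta=p_*(\alpha_{\rm th}(\theta)\theta_y/\theta)_y$ has a self-similar solution $\theta=\Theta(z)$, $z=y/\sqrt{1+t}$, joining $\theta_*$ to $\theta^*$. It satisfies $|\Theta^{(k)}(z)|\le C\delta_2e^{-cz^2}$ for $k=1,2,3$; see \cite{HXY}. Define $U_2$ by
\[
\theta=\Theta,\qquad v=\theta/p_*,\qquad u=\Bigl(u_{1*}+\frac{2\alpha_{\rm th}(\theta)\theta_y}{5\theta},\,0,\,0\Bigr),
\]
and $G_2$ by \eqref{eq:CE}. With a smaller $c$, put
\[
\omega_2=\delta_2(1+t)^{-1/2}e^{-cz^2},\qquad \tom_2=(1+t)^{-1/2}\omega_2 .
\]
The first equation of \eqref{eq:NS} holds exactly. The errors in the other two are $\dot u_1-\frac43(\mu u_{1y}/v)_y$ and $-\frac43\mu u_{1y}^2/v$. Thus \eqref{eq:maj} holds, and
\begin{equation}\label{eq:con}
|u_{1y}|+|\cK(H_2)|_{1/\nu}\le C\tom_2,\qquad |P\cK(H_2)|\le C(1+t)^{-1}\omega_2 .
\end{equation}

\subsubsection*{Boltzmann shock profile}
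Let $\sigma_j$ be the Lagrangian speed of the shock. For a small fixed $c$, put
\[
\omega_j=\delta_j^2e^{-c\delta_j|y-\sigma_jt|},\qquad \tom_j=\delta_j\omega_j,\qquad \varsigma_j=\varsigma\bigl(\beta_j(y-\sigma_jt)\bigr),\qquad \beta_j=\frac{\gamma\delta_j}{2d_j}.
\]
Then $\varsigma_j':=\partial_y\varsigma_j$ is a probability density, and $\delta_j\varsigma_j'\le C\omega_j$. The next lemma is derived from \cite{MZ} in Appendix \ref{app:shock}.

\begin{lemma}\label{lem:shock}
There is a solution $H_j(y-\sigma_jt)$ of $\cK(H_j)=0$ that joins the end states of the shock and satisfies \eqref{eq:maj}. Moreover,
\begin{equation}\label{eq:burg}
|U_{j,y}+\delta_j\varsigma_j'e_j|\le o(1)\,\omega_j,
\end{equation}
where $o(1)\to0$ as $\delta\to0$.
\end{lemma}

\section{Main proposition: a priori estimates}\label{sec:4}

\subsection{Composite approximate wave}
Let $h$ solve \eqref{eq:h} on $[0,T]$, with $\|h\|_{*,T}\le\eps$ and with the regularity given by Lemma \ref{lem:loc}. Its density $\rho_h$ and momentum $m_h$ satisfy $\partial_t\rho_h+\partial_xm_h=0$ and $|\rho_h-1|+|m_h|\le C\eps$. Hence its mass coordinate $y(t,x)$ exists, and $(t,x)\mapsto(t,y)$ is bi-Lipschitz. From now on every function is viewed in both coordinate systems. Thus $\partial_x=\rho_h\partial_y$ and $dy=\rho_h\,dx$. A subscript $t$ means the derivative at fixed $x$.

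Let $\cS\subset\{1,3\}$ be the set of shocks. For $j\in\cS$, the functions $U_j,G_j,\omega_j,\tom_j,\varsigma_j$ are translated in $y$ by a shift $X_j(t)$. Put
\[
\bar U=U_1+U_2+U_3-U_*-U^*,\qquad \bar G=\sum_jG_j,\qquad \bar h=\cM(\bar U)+\bar G,
\]
and $\omega=\sum_j\omega_j$, $\tom=\sum_j\tom_j$. Define the residual $\cR$ by
\begin{equation}\label{eq:res}
\cK(\bar h)=\cR-\sum_{j\in\cS}\dot X_j\bigl(\cM'(\bar U)U_{j,y}+G_{j,y}\bigr).
\end{equation}

\subsection{Perturbation variables}
Let $0<k_0<1$, and let $\chi$ be the Fourier projection in $x$ onto $|k|\le k_0$. Define
\begin{equation}\label{eq:var}
\begin{gathered}
g=h-\bar h,\qquad \phi=\chi(Pg+Kg_x),\qquad U=\bar U+\phi,\\
q=P^\perp\bigl(\cM(U)-\cM(\bar U)\bigr),\qquad r=h-\cM(U)-\bar G .
\end{gathered}
\end{equation}
Then $g=\phi+q+r$ and $\|\phi\|_{H^1}+\|\phi\|_{L^\infty}\le C\|g\|$. The remainder $r$ contains the high frequencies of the moments as well as a microscopic part.

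\subsection{Dynamical shifts and weight function}
For $j\in\cS$, put $\phi_j=\ip\phi{e_j}$ and $\phi_j^\perp=\phi-\phi_je_j$. The shifts and the weight are
\begin{equation}\label{eq:shift}
\dot X_j=\int\varsigma_j'\,\phi_j\,dy,\quad X_j(0)=0,\qquad\qquad a=1+\sum_{j\in\cS}\pm\sqrt{\delta_j}\,\varsigma_j .
\end{equation}
The right side of the differential equation is continuous in $t$ and locally Lipschitz in $(X_j)$. It is bounded by $C\|g\|$. So the shifts exist as long as $\|g\|$ stays bounded.

\subsection{Main proposition}
With $\varpi=(1+t+y^2)^{-1}$, put
\[
\cD=\|\phi_x\|^2+\sum_{j\in\cS}\Bigl(\delta_j\dot X_j^2+\int\omega_j|\phi|^2dy\Bigr),\qquad \cW=\int\varpi|\phi|^2dy,\qquad \cA=\cD+\cW+\|r\|_\nu^2 .
\]

\begin{proposition}\label{prop:main}
There are $k_0$ and $C$ such that the following holds for all small $\eps>0$ and all $T>0$. If
\begin{equation}\label{eq:boot}
\delta\le\eps,\qquad \|h\|_{*,T}\le\eps,\qquad \sup_{t\le T}\|g(t)\|\le\eps,
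\end{equation}
then
\begin{equation}\label{eq:apriori}
\sup_{t\le T}\|g(t)\|^2+\int_0^T\cA\,dt\le C\bigl(\|g(0)\|^2+\delta^{2/3}\bigr).
\end{equation}
\end{proposition}

In the rest of this section and in Sections \ref{sec:6}--\ref{sec:8} we assume \eqref{eq:boot}. It implies
\begin{equation}\label{eq:small}
|\bar U|+|\phi|+|r|_2+|\dot X_j|\le C\eps,\qquad \|\phi\|_{L^\infty}^2\le C\|\phi\|\|\phi_x\|\le C\eps\|\phi_x\| .
\end{equation}
There the constants $c,C$ are independent of $k_0$, $\eps$, $T$ and the wave strengths, while $C_0$ may depend on $k_0$. The symbol $o(1)$ denotes a quantity that tends to $0$ with $\eps$, uniformly in the other parameters.

\subsection{Wave interaction estimates}
Put
\begin{gather*}
\iota=\sum_j\omega_j|\bar U-U_j|+\sum_{i\ne j}\omega_i\omega_j,\\
n(t)=\ell(t)^{4/3}+\delta^{4/3}(1+t)^{-4/3}+\sum_{i\ne j}\delta_i\delta_je^{-c\delta_it}.
\end{gather*}
Note that $\int_0^\infty n\,dt\le C\delta^{2/3}$.

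\begin{lemma}\label{lem:int}
We have
\begin{gather}
\|\iota\|_{L^1}+\sum_{j\in\cS}\delta_j^{-1}\|\omega_j(\bar U-U_j)\|_{L^1}^2+\|\cR\|_{1/\nu}^2+\|P\cR\|_{L^1}^{4/3}\le Cn,\label{eq:int1}\\
\|\omega\phi\|^2+\int\tom|\phi|^2dy\le C\eps(\cA+n),\qquad \int|P\cR||\phi|\,dy\le C(\eps\cA+n).\label{eq:int2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\Omega_1=\{y<-t/2\}$, $\Omega_2=\{|y|\le t/2\}$ and $\Omega_3=\{y>t/2\}$. Since $\cs_0>1$ and $|\dot X_j|\le C\eps$, the $j$th wave is in its tail outside $\Omega_j$. There, $\omega_j$ and the distance from $U_j$ to its end state on that side are at most $C\delta_je^{-c\delta_jt}$. The same bound holds for $\int_{\Omega_j^c}\omega_j\,dy$.

Now $\bar U-U_j$ is the sum over $i\ne j$ of the differences between $U_i$ and its end state facing the $j$th wave. Integrating separately over $\Omega_j$ and its complement,
\[
\int\omega_j\Bigl(|\bar U-U_j|+\sum_{i\ne j}\omega_i\Bigr)dy\le C\sum_{i\ne j}\delta_i\delta_j\bigl(e^{-c\delta_it}+e^{-c\delta_jt}\bigr).
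\]
This bounds the first two terms of \eqref{eq:int1}. By \eqref{eq:KH} and \eqref{eq:maj},
\[
\Bigl|\cR-\sum_{j\notin\cS}\cK(H_j)\Bigr|_{1/\nu}\le C\iota .
\]
Since $\|\iota\|_{L^1\cap L^\infty}\le C$, the other two terms are bounded by \eqref{eq:rar} and \eqref{eq:con}.

For a shock, $\int\tom_j|\phi|^2dy\le\delta_j\cD$. For the contact wave, $\tom_2\le C\delta_2\varpi$. For a rarefaction, \eqref{eq:rar} and \eqref{eq:small} give $\int\tom_j|\phi|^2dy\le C\eps\ell\|\phi_x\|\le C\eps(\cD+n)$. Also $\omega^2\le C\tom$. Finally,
\[
\|P\cR\|_{L^1}\|\phi\|_{L^\infty}\le Cn^{3/4}(\eps\|\phi_x\|)^{1/2}\le C(n+\eps^2\cD).\qedhere
\]
\end{proof}

\section{Proof of the main result}\label{sec:5}

In this section we take Proposition \ref{prop:main} for granted. We fix $k_0$, and we fix $\eps$ so small that Lemmas \ref{lem:loc} and \ref{lem:sup} also apply.

\subsection{Global continuation}
After rescaling, \eqref{eq:data} gives $\|h_0\|_*\le C(\eps_1+\delta)$. At $t=0$, each profile is within $C\sqrt{\delta_j}$ of a step in $L^2$. Hence $\|g(0)\|^2\le C(\eps_1^2+\delta)$. Choose $\delta_0,\eps_0$ so that $E_0$ is much smaller than $\eps^2$.

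Suppose that $h$ exists on $[0,T]$, $T\ge0$, with $\|h\|_{*,T}\le\eps/4$. By Lemma \ref{lem:loc} it extends to $[0,T+T_0]$, with $\|h\|_{*,T+T_0}\le\eps$. Solve \eqref{eq:shift} starting from $t=0$. The function $\|g(t)\|$ is continuous. As long as it is at most $\eps$, \eqref{eq:apriori} gives $\|g\|^2\le CE_0<\eps^2$. So \eqref{eq:apriori} holds on $[0,T+T_0]$.

In particular $\|h\|_{\rm ul}\le\|g\|+C\delta\le CE_0^{1/2}$. Lemma \ref{lem:sup} with $\vartheta=0$ and $h_*=0$ then gives $\|h\|_{*,T+T_0}\le CE_0^{1/2}\le\eps/4$. By induction $h$ is global, and
\begin{equation}\label{eq:glob}
\|h\|_{*,\infty}^2+\sup_{t\ge0}\|g(t)\|^2+\int_0^\infty\cA\,dt\le CE_0 .
\end{equation}
Uniqueness and nonnegativity follow from Lemma \ref{lem:loc}. This proves (i).

\subsection{Convergence to the Riemann solution}
Let $U^L(t,y)$ be the Riemann solution in its own mass coordinate. By \eqref{eq:glob},
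\begin{equation}\label{eq:X}
\delta_jX_j(t)^2\le CE_0\,t .
\end{equation}
Compare each $U_j$ with the corresponding inviscid wave in $L^1_y$. The distance is at most $C+C\delta_j|X_j|$ for a shock, $C$ for a rarefaction, and $C\delta_2\sqrt{1+t}$ for the contact wave. Therefore
\begin{equation}\label{eq:L1}
\|\bar U-U^L\|_{L^1_y}\le C(1+\sqrt{\delta t}),\qquad \|\bar U-U^L\|_{L^\infty}\le C\delta .
\end{equation}
Since $\|\bar G\|\le C\delta$, we obtain
\begin{equation}\label{eq:Lag}
\int|h-\cM(U^L)|_2^2\,dy\le C\bigl(E_0+\delta^{3/2}\sqrt t\bigr).
\end{equation}

\subsubsection*{The Eulerian upper bound}
Let $x(t,y)$ and $x^E(t,y)$ be the inverses of the mass coordinates of $h$ and of $U^E$. Put $\mathsf d=x-x^E$. Then $\mathsf d(0,0)=0$, and $\mathsf d_y$ and $\dot{\mathsf d}$ are the differences of $v$ and of $u_1$ between the two flows.

Fix $t$, and let $J=\{|y|\le10(1+t)\}$. By \eqref{eq:glob} and \eqref{eq:L1}, at each time in $[0,t]$ we have
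\[
\int_J\bigl(|\mathsf d_y|+|\dot{\mathsf d}|\bigr)dy\le C\int_J\bigl(|Pg|+|\bar U-U^L|\bigr)dy\le C\sqrt{1+t}.
\]
So at each such time the oscillation of $\mathsf d$ over $J$ is at most $C\sqrt{1+t}$. The mean of $\mathsf d$ over $J$ is initially at most $C\sqrt{1+t}$, and it changes by at most $Ct\sqrt{1+t}/|J|$. Hence
\begin{equation}\label{eq:disp}
|\mathsf d(t,y)|\le C\sqrt{1+t}\qquad(y\in J).
\end{equation}
For $y\notin J$, the points $x(t,y)$ and $x^E(t,y)$ lie outside the fan of waves, on the same side. The total variation of $U^E(t,\cdot)$ is at most $C\delta$. It follows that
\[
\int|U^E(t,x(t,y))-U^L(t,y)|^2dy\le C\delta^2\sqrt{1+t}.
\]
Thus \eqref{eq:Lag} also holds for $\int|h-\cM(U^E)|_2^2\,dx$.

\subsubsection*{The lower bound}
Assume $\delta_2>0$. Let $I$ be the set of $y$ for which $\Theta(y/\sqrt{1+t})$ lies in the middle third between $\theta_*$ and $\theta^*$. The bound on $\Theta'$ gives $|I|\ge c\sqrt{1+t}$ and $I\subset\{|y|\le C\sqrt{1+t}\}$.

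Let $t$ exceed a large constant. By \eqref{eq:disp}, for $y\in I$ the point $x(t,y)$ lies between the first and third waves of $U^E$. There $\theta^E\in\{\theta_*,\theta^*\}$, so $|U_2-U^E|\ge c\delta_2$. Also $I\subset\Omega_2$, so the tail bounds give $\int_I|\bar U-U_2|^2dy\le C$. Since
\[
|h-\cM(U^E)|_2\ge|U_2-U^E|-|\bar U-U_2|-|g|_2,
\]
we obtain
\[
\int|h-\cM(U^E)|_2^2\,dx\ge c\,\delta_2^2\sqrt t-C .
\]
For bounded $t$ this is trivial. The same argument applies to $U^L$.

To return to the Knudsen number, replace $t$ by $t/\kappa$ and multiply the integrals by $\kappa$. This proves (ii).

\subsection{Uniform convergence}
In case (iii), the rescaled solution $h$ does not depend on $\kappa$. Consider points $(t_0,x_0)$ with $|x_0/t_0-s|\ge\eta$ for all $s\in\Sigma$, and put $h_*=\cM(U^E(t_0,x_0))$. It suffices to show that $|h-h_*|_2\to0$ essentially uniformly on the unit neighborhood of $(t_0,x_0)$ as $t_0\to\infty$, uniformly in $x_0$.

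Fix $\Lambda>0$. By \eqref{eq:X} and \eqref{eq:disp}, the shock and contact layers stay within $O(\sqrt t)$ of the jumps of $U^E$. The smooth rarefactions converge uniformly to the fans. Hence $|\bar h-h_*|_2\to0$ uniformly on $\{|t-t_0|+|x-x_0|\le\Lambda\}$. Moreover,
\[
\|g\|_{\rm ul}^4\le C\bigl(\|\phi\|_{L^\infty}^4+\|r\|^4\bigr)\le C\cA,
\]
and the right side is integrable in time. Lemma \ref{lem:sup} with $\vartheta=\vartheta_0$ therefore gives
\[
\limsup_{t_0\to\infty}\|\mathsf w\,(h-h_*)\|_{*,\infty}\le Ce^{-\vartheta_0\Lambda}.
\]
Letting $\Lambda\to\infty$ proves (iii). \qed

\section{Microscopic and high-frequency estimates}\label{sec:6}

\subsection{The parabolic system}
We have $(\partial_t+\xi_1\partial_x)\bar h=\dot{\bar h}+(\xi_1\rho_h-m_h)\bar h_y$. Using also $L\cM=\Gamma(\cM,\cM)$, we find
\begin{equation}\label{eq:g}
g_t+\xi_1g_x+Lg=Lq+\cN+S,
\end{equation}
where
\begin{align*}
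\cN&=2\Gamma\bigl(\cM(U)-\cM(\bar U),\bar G\bigr)+2\Gamma\bigl(\cM(U)+\bar G,r\bigr)+\Gamma(r,r),\\
S&=-\cK(\bar h)-\bigl(\xi_1(\rho_h-\bar\rho)-(m_h-\bar m)\bigr)\bar h_y .
\end{align*}
Consequently $\tilde g=\phi+r$ satisfies
\begin{equation}\label{eq:gt}
\tilde g_t+\xi_1\tilde g_x+L\tilde g=Z:=\cN+S-q_t-\xi_1q_x .
\end{equation}

\begin{lemma}\label{lem:par}
There is an $\fN$-valued function $R$ such that
\begin{equation}\label{eq:par}
U_t+F(U)_x=(D\phi_x+R-P\xi_1\bar G)_x,
\end{equation}
and
\begin{gather}
\|R\|^2\le Ck_0^2\cA+C_0(\eps\cA+n),\qquad \|R_x\|^2\le C(\cA+n),\label{eq:R}\\
\|Z\|_{1/\nu}^2+\|q_x\|_\nu^2\le C(\eps\cA+n).\label{eq:Z}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:coer}, \eqref{eq:maj}, \eqref{eq:res}, \eqref{eq:small} and $P^\perp\cM'(0)=0$,
\begin{gather*}
|\cN|_{1/\nu}\le C\bigl(\omega|\phi|+\eps|r|_\nu\bigr),\qquad |S|_{1/\nu}\le|\cR|_{1/\nu}+C\omega\bigl(|\phi|+|r|_2\bigr)+C\sum_{j\in\cS}|\dot X_j|\omega_j,\\
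|q_x|_\nu\le C\bigl(\eps|\phi_x|+\omega|\phi|\bigr),\qquad |q_t|_\nu\le C\bigl(\eps|\phi_t|+\omega|\phi|\bigr).
\end{gather*}
For a shock, $\|\omega_j\|^2\le C\delta_j^3$. So Lemma \ref{lem:int} gives
\begin{equation}\label{eq:src}
\|\cN\|_{1/\nu}^2+\|S\|_{1/\nu}^2+\|q_x\|_\nu^2\le C(\eps\cA+n).
\end{equation}

Apply $P$ and $K$ to \eqref{eq:g} and use Lemma \ref{lem:K}:
\begin{align*}
(Pg)_t&=-APg_x-P\xi_1P^\perp g_x+PS,\\
(Kg)_t&=-K\xi_1g_x+P\xi_1P^\perp g-P\xi_1q+K(\cN+S).
\end{align*}
The terms containing $P^\perp g$ cancel in $\phi_t$. Hence
\begin{equation}\label{eq:phi}
\phi_t+A\phi_x=\chi\bigl(\mathsf Tg_x-P\xi_1q+K(\cN+S)\bigr)_x+\chi PS .
\end{equation}
Now we use the three identities
\begin{gather*}
\chi\mathsf Tg_x=D\phi_x+\chi\mathsf T(q+r)_x,\qquad F(U)-F(\bar U)=A\phi+P\xi_1q,\\
PS=-P(\bar h_t+\xi_1\bar h_x)=-\bar U_t-F(\bar U)_x-P\xi_1\bar G_x .
\end{gather*}
They turn \eqref{eq:phi} into \eqref{eq:par}, with
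\[
R=(1-\chi)\bigl(P\xi_1q-\partial_x^{-1}PS\bigr)+\chi\bigl(\mathsf T(q+r)_x+K(\cN+S)\bigr).
\]
On $L^2_x$, the operator $\chi\partial_x$ has norm $k_0$ and $(1-\chi)\partial_x^{-1}$ has norm $1/k_0$. So \eqref{eq:R} follows from \eqref{eq:src}. In the same way, \eqref{eq:phi} gives $\|\phi_t\|^2\le C(\cA+n)$. This bounds $q_t$ and proves \eqref{eq:Z}.
\end{proof}

\subsection{Estimate of the kinetic remainder}

\begin{lemma}\label{lem:r}
If $k_0$ and $\eps$ are small, then
\[
\sup_{t\le T}\|g\|^2+\int_0^T\|r\|_\nu^2\,dt\le C\sup_{t\le T}\|\phi\|^2+C\int_0^T\cD\,dt+C_0\Bigl(\|g(0)\|^2+\int_0^T(\eps\cA+n)\,dt\Bigr).
\]
\end{lemma}

\begin{proof}
\emph{High frequencies.} Let $\hat g$ be the Fourier transform of $\tilde g$. It equals $\hat r$ for $|k|>k_0$. From \eqref{eq:gt} and \eqref{eq:coer},
\[
\partial_t|\hat g|_2^2+c|P^\perp\hat g|_\nu^2\le2|\hat Z|_{1/\nu}|\hat g|_\nu .
\]
Put $\mathcal I=(1+k^2)^{-1}\operatorname{Re}\ip{ikK\hat g}{P\hat g}$, so that $|\mathcal I|\le C|\hat g|_2^2$. We have
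\[
\partial_tK\hat g=-ikK\xi_1\hat g+P\xi_1P^\perp\hat g+K\hat Z,\qquad \partial_tP\hat g=-ikAP\hat g-ikP\xi_1P^\perp\hat g+P\hat Z .
\]
In $\partial_t\mathcal I$, the first terms of these two formulas combine to $-k^2(1+k^2)^{-1}\operatorname{Re}\ip{\mathsf T\hat g}{P\hat g}$. Since $\mathsf T=D>0$ on $\fN$, Young's inequality gives
\[
\partial_t\mathcal I+\frac{ck^2}{1+k^2}|P\hat g|^2\le C|P^\perp\hat g|_2^2+C|\hat Z|_{1/\nu}|\hat g|_2 .
\]
Add a small multiple of this inequality to the first one, and integrate over $|k|>k_0$ and in time:
\begin{equation}\label{eq:high}
\sup_{t\le T}\|(1-\chi)r\|^2+\int_0^T\|(1-\chi)r\|_\nu^2\,dt\le C_0\Bigl(\|g(0)\|^2+\int_0^T\|Z\|_{1/\nu}^2\,dt\Bigr).
\end{equation}

\emph{Low frequencies.} The function $r^\flat=\chi P^\perp r$ solves
\[
r^\flat_t+P^\perp\xi_1r^\flat_x+Lr^\flat=\chi P^\perp Z-P^\perp\xi_1(\phi+\chi Pr)_x .
\]
Therefore
\[
\frac d{dt}\|r^\flat\|^2+c\|r^\flat\|_\nu^2\le C\bigl(\|Z\|_{1/\nu}^2+\|\phi_x\|^2+k_0^2\|\chi r\|^2\bigr).
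\]
By \eqref{eq:var}, $\chi Pr=-\chi Kg_x$. Hence
\[
\|\chi Pr\|\le C\bigl(\|\phi_x\|+\|q_x\|+k_0\|\chi r\|\bigr),\qquad \|\chi Pr\|\le Ck_0\|g\| .
\]
For small $k_0$, the terms $k_0\|\chi r\|$ are absorbed. We combine the result with \eqref{eq:high} and \eqref{eq:Z}, and use
\[
\|g\|\le C\|\phi\|+\|(1-\chi)r\|+\|r^\flat\|+Ck_0\|g\| .\qedhere
\]
\end{proof}

\section{Macroscopic estimates}\label{sec:7}

In Sections \ref{sec:7} and \ref{sec:8}, the letters $\rho,m,v,u,\theta,p,\cs$ refer to $U=\bar U+\phi$. Barred letters refer to $\bar U$, and $\Delta$ denotes the difference of the two. Both $U$ and $\bar U$ belong to $H^1_{\rm loc}$ in either coordinate system, so the chain rule applies.

\subsection{Evolution of quadratic functionals}
Let $\Xi(U,\bar U)$ be smooth, and suppose that it vanishes together with its gradient when $U=\bar U$. Put $Y=\nabla_U\Xi$ and
\[
[\Xi]=\dot\Xi-\ip Y{\fe(U)}-\ip{\nabla_{\bar U}\Xi}{\fe(\bar U)} .
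\]
Thus $[\Xi]$ is the expression obtained for $\dot\Xi$ by substituting \eqref{eq:LE} for both states.

\begin{lemma}\label{lem:Xi}
For every Lipschitz weight $b(t,y)$ with $|b|\le2$,
\begin{equation}\label{eq:Xi}
\begin{aligned}
\frac d{dt}\int b\,\Xi\,dy={}&\int\bigl(\dot b\,\Xi+b[\Xi]\bigr)dy-\int\ip{(b\rho Y)_x}{D\phi_x+R}\,dx\\
&+\sum_{j\in\cS}\dot X_j\int b\ip Y{U_{j,y}}\,dy+O(\eps^{1/2}\cA+n).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Put $\mathcal J=D\phi_x+R$. Since $Ph=U+Pr$, we have
\[
U_t+F(U)_x=\dot U+(\rho_hF'(U)-m_h)U_y=\fe(U)+O\bigl(|r|_2(|\phi_x|+\omega)\bigr).
\]
By \eqref{eq:KH} and \eqref{eq:res},
\[
\fe(\bar U)=P\cR-\sum_{j\in\cS}\dot X_jU_{j,y}-\bar\rho P\xi_1\bar G_y .
\]
Together with \eqref{eq:par}, this gives
\[
\fe(U)-\fe(\bar U)=\mathcal J_x+\sum_{j\in\cS}\dot X_jU_{j,y}+O\bigl(|P\cR|+\tom|\phi|+|r|_2(|\phi_x|+\omega)\bigr).
\]
Now $|Y|\le C|\phi|$ and $|Y+\nabla_{\bar U}\Xi|\le C|\phi|^2$. In the term containing $\mathcal J_x$, write $dy=(\rho+O(|r|_2))\,dx$ and integrate the part with $\rho$ by parts. This yields \eqref{eq:Xi}, with an error at most
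\[
C\int\Bigl(|\phi||r|_2\bigl(|\phi_x|+|\mathcal J_x|+\omega\bigr)+|P\cR||\phi|+\tom|\phi|^2+\sum_{j\in\cS}|\dot X_j|\omega_j|\phi|^2\Bigr)dy .
\]
By \eqref{eq:R} and $\|\phi_{xx}\|\le\|\phi_x\|$, we have $\|\mathcal J_x\|^2\le C(\cA+n)$. The claim follows from \eqref{eq:small} and \eqref{eq:int2}.
\end{proof}

\subsection{Relative entropy method}
Let $\Phi(z)=z-1-\log z$, and put
\[
\cH=\bar\theta\,\Phi(v/\bar v)+\tfrac32\bar\theta\,\Phi(\theta/\bar\theta)+\tfrac12|\Delta u|^2 .
\]
The Hessian of $\cH$ in $U$ at $U=\bar U=0$ is the identity, so $\cH\sim|\phi|^2$. With $\alpha_1=\Delta v/\bar v$ and $\alpha_2=\Delta\theta/\bar\theta$, a direct computation from \eqref{eq:LE} gives
\[
[\cH]=-(\Delta p\,\Delta u_1)_y-\bar u_{1y}\mathcal B,
\]
where
\begin{equation}\label{eq:Bq}
\begin{aligned}
\mathcal B&=\Delta p+\bar p\bigl(\alpha_1+\tfrac23\Phi(1+\alpha_1)-\log(1+\alpha_2)\bigr)\\
&=\bar p\bigl(\tfrac43\alpha_1^2-\alpha_1\alpha_2+\tfrac12\alpha_2^2+O(|\alpha_1|^3+|\alpha_2|^3)\bigr)\ge0 .
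\end{aligned}
\end{equation}
By \eqref{eq:ej}, the quadratic part of $\mathcal B$ at $\bar U=0$ takes the value $2/3$ on $e_1$ and on $e_3$. In terms of the entropy $\mathfrak s=\log v+\frac32\log\theta$, we also have
\begin{equation}\label{eq:Hq}
\cH=\tfrac12\bigl(\bar\cs^{\,-2}(\Delta p)^2+|\Delta u|^2+\tfrac25\bar\theta(\Delta\mathfrak s)^2\bigr)+O(|\phi|^3).
\end{equation}

\begin{lemma}\label{lem:H}
With the weight $a$ of \eqref{eq:shift},
\[
\frac d{dt}\int a\cH\,dy+c\,\cD\le o(1)\cA+C\bigl(\|R\|^2+n\bigr).
\]
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:Xi} with $\Xi=\cH$ and $b=a$. Write $\mathcal E$ for any quantity bounded by $o(1)\cA+C(\|R\|^2+n)$. Note that $a=1+O(\eps^{1/2})$ and $a_y^2\le C\tom$.

\emph{Step 1: the diffusion.} We have
\[
|(a\rho Y)_x-\phi_x|\le C\bigl(\eps^{1/2}|\phi_x|+\tom^{1/2}|\phi|\bigr).
\]
By \eqref{eq:int2} and Young's inequality, the second term on the right of \eqref{eq:Xi} is at most
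\[
-\tfrac9{10}\int\ip{D\phi_x}{\phi_x}\,dx+\mathcal E .
\]

\emph{Step 2: the shifts.} We have $aY=\phi+O(\eps^{1/2}|\phi|)$. By \eqref{eq:burg} and \eqref{eq:shift},
\[
\dot X_j\int a\ip Y{U_{j,y}}\,dy=-\delta_j\dot X_j^2+o(1)|\dot X_j|\int\omega_j|\phi|\,dy=-\delta_j\dot X_j^2+\mathcal E .
\]
Here we used $\int\omega_j|\phi|\,dy\le C(\delta_j\cD)^{1/2}$.

\emph{Step 3: the term $-a\bar u_{1y}\mathcal B$.} Up to $O(\iota)$, the derivative $\bar u_{1y}$ is the sum of the velocity gradients of the three profiles. The error contributes $\mathcal E$, by \eqref{eq:int1}. A rarefaction contributes a nonpositive term, by \eqref{eq:Bq}. The contact wave contributes $\mathcal E$, by \eqref{eq:con} and \eqref{eq:int2}. For a shock, \eqref{eq:ej} and \eqref{eq:burg} show that the velocity gradient is $-\delta_j\varsigma_j'/\sqrt2+o(1)\omega_j$. Since $\frac1{\sqrt2}\cdot\frac23<\frac12$, Young's inequality gives
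\[
-\int a\bar u_{1y}\mathcal B\,dy\le\sum_{j\in\cS}\delta_j\int\varsigma_j'\bigl(\tfrac12\phi_j^2+C|\phi_j^\perp|^2\bigr)dy+\mathcal E .
\]

\emph{Step 4: the derivatives of the weight.} After an integration by parts, the remaining terms are
\[
\int(\dot a\cH+a_y\Delta p\,\Delta u_1)\,dy=-\sum_{j\in\cS}\sqrt{\delta_j}\int\varsigma_j'\bigl(|\sigma_j|\cH\mp\Delta p\,\Delta u_1\pm\dot X_j\cH\bigr)dy .
\]
We have $\bigl||\sigma_j|-\bar\cs\bigr|\le C(\delta_j+|\bar U-U_j|)$. So \eqref{eq:Hq} gives
\begin{gather*}
|\sigma_j|\cH\mp\Delta p\,\Delta u_1=\mathcal Q_j+O\bigl((\delta_j+|\bar U-U_j|+|\phi|)|\phi|^2\bigr),\\
\mathcal Q_j=\frac{\bar\cs}2\Bigl(\bigl(\Delta p/\bar\cs\mp\Delta u_1\bigr)^2+(\Delta u_2)^2+(\Delta u_3)^2+\tfrac25\bar\theta(\Delta\mathfrak s)^2\Bigr).
\end{gather*}
By \eqref{eq:small}, \eqref{eq:int1} and $\delta_j\varsigma_j'\le C\omega_j$, the four error terms satisfy
\begin{align*}
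\delta_j^{3/2}\int\varsigma_j'|\phi|^2dy&\le C\eps^{1/2}\cD,\\
\sqrt{\delta_j}\int\varsigma_j'|\bar U-U_j||\phi|^2dy&\le Cn^{1/2}\|\phi\|_{L^\infty}^2\le C\eps(\cD+n),\\
\sqrt{\delta_j}\int\varsigma_j'|\phi|^3dy&\le\|\phi\|_{L^\infty}^2\Bigl(\delta_j\int\varsigma_j'|\phi|^2dy\Bigr)^{1/2}\le C\eps\cD,\\
\sqrt{\delta_j}\,|\dot X_j|\int\varsigma_j'|\phi|^2dy&\le\sqrt{\delta_j}\,|\dot X_j|\,\|\phi\|_{L^\infty}^2\le C\eps\cD .
\end{align*}
Up to $O(\eps|\phi|)$, the four quantities squared in $\mathcal Q_j$ are linear forms in $\phi$ with common kernel $\R e_j$. Hence $\mathcal Q_j\ge c|\phi_j^\perp|^2-C\eps^2|\phi|^2$. Since $\mathcal Q_j\ge0$, we may first replace the factor $\sqrt{\delta_j}$ by the smaller number $c\eps^{-1/2}\delta_j$. The terms of this step are therefore at most
\[
-c\eps^{-1/2}\sum_{j\in\cS}\delta_j\int\varsigma_j'|\phi_j^\perp|^2dy+\mathcal E .
\]

\emph{Step 5: the Poincar\'e inequality.} We use the following inequality from \cite{KV}:
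\[
\int_0^1\psi^2dz-\Bigl(\int_0^1\psi\,dz\Bigr)^2\le\frac12\int_0^1z(1-z)\psi'(z)^2\,dz .
\]
Take $z=\varsigma_j$, for which $z_y=\beta_jz(1-z)$. Then
\[
\frac{\delta_j}2\int\varsigma_j'\phi_j^2\,dy\le\frac{\delta_j}2\dot X_j^2+\frac{\delta_j}{4\beta_j}\int\phi_{j,y}^2\,dy,\qquad \frac{\delta_j}{4\beta_j}=\frac{3d_j}{4\sqrt2}<0.54\,d_j .
\]
Since $D$ commutes with the $\Pi_j$,
\[
\ip{D\phi_x}{\phi_x}=d_1\ip{\phi_x}{e_1}^2+d_3\ip{\phi_x}{e_3}^2+\ip{D\Pi_2\phi_x}{\Pi_2\phi_x}.
\]
Also $\int\phi_{j,y}^2dy=(1+O(\eps))\int\phi_{j,x}^2dx$. Summing Steps 1--4, we obtain for small $\eps$
\[
\frac d{dt}\int a\cH\,dy+c\|\phi_x\|^2+c\sum_{j\in\cS}\delta_j\Bigl(\dot X_j^2+\int\varsigma_j'|\phi_j^\perp|^2dy\Bigr)\le\mathcal E .
\]
It remains to recover $\int\omega_j|\phi|^2dy$. Integrate $|\phi(y)-\phi(y')|^2\le C|y-y'|\|\phi_x\|^2$ against $\omega_j(y)\varsigma_j'(y')$. This gives
\[
\int\omega_j|\phi|^2dy\le C\|\phi_x\|^2+C\delta_j\Bigl|\int\varsigma_j'\phi\,dy\Bigr|^2\le C\|\phi_x\|^2+C\delta_j\Bigl(\dot X_j^2+\int\varsigma_j'|\phi_j^\perp|^2dy\Bigr).\qedhere
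\]
\end{proof}

\section{Completion of the proof of the main proposition}\label{sec:8}

Only $\cW$, which comes from the contact wave, remains to be estimated.

\begin{lemma}\label{lem:W}
We have
\[
\int_0^T\cW\,dt\le C\sup_{t\le T}\|\phi\|^2+\int_0^T\bigl(C\cD+o(1)\cA+C\|R\|^2+Cn\bigr)dt .
\]
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:Xi} twice, with weights satisfying $|b_y|\le2\varpi^{1/2}$. For such a weight,
\[
\|(b\rho Y)_x\|\le C\bigl(\|\phi_x\|+\|\omega\phi\|+\cW^{1/2}\bigr),
\]
and the shift terms in \eqref{eq:Xi} are at most $C\cD$. So for every $\eta\in(0,1)$,
\begin{equation}\label{eq:Wb}
\Bigl|\int_0^T\!\!\int\bigl(\dot b\,\Xi+b[\Xi]\bigr)dy\,dt\Bigr|\le C\sup_{t\le T}\|\phi\|^2+\int_0^T\Bigl(\eta\cW+\frac C\eta\bigl(\cD+\|R\|^2\bigr)+o(1)\cA+Cn\Bigr)dt .
\end{equation}

\emph{Contact modes.} Take $\psi=(\Delta\mathfrak s,\Delta u_2,\Delta u_3)$, $\Xi=|\psi|^2$ and $b=y^2\varpi$. Then $[\Xi]=0$ and $\dot b=-y^2\varpi^2$. For $|y|\ge\sqrt{1+t}$ we have $\varpi\le2y^2\varpi^2$. Apply Poincar\'e's inequality on $|y|\le2\sqrt{1+t}$ to get
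\[
\int\varpi|\psi|^2dy\le C\int y^2\varpi^2|\psi|^2dy+C\|\psi_y\|^2 .
\]
Here $\|\psi_y\|^2\le C\cD+C\eps(\cA+n)$ by \eqref{eq:int2}.

\emph{Acoustic modes.} Take $\Xi=\Delta p\,\Delta u_1$ and $b=(1+t)^{-1/2}\arctan(y/\sqrt{1+t})$. Then $b_y=\varpi$, $|b|\le2(1+t)^{-1/2}$ and $|\dot b|\le C(1+t)^{-3/2}$. Under \eqref{eq:LE} one has $\dot p=-\cs^2u_{1y}$. Therefore
\[
[\Xi]=-\tfrac12\bigl((\Delta p)^2\bigr)_y-\tfrac12\cs^2\bigl((\Delta u_1)^2\bigr)_y-\Delta(\cs^2)\,\bar u_{1y}\Delta u_1 .
\]
Integrating by parts,
\begin{align*}
\int\bigl(\dot b\,\Xi+b[\Xi]\bigr)dy\ge{}&\frac12\int\varpi\bigl((\Delta p)^2+\cs^2(\Delta u_1)^2\bigr)dy-\frac{C\|\phi\|^2}{(1+t)^{3/2}}\\
&-\frac C{(1+t)^{1/2}}\int(\omega+|\phi_x|)|\phi|^2dy .
\end{align*}
In the last term, a shock contributes at most $C\cD$, and the contact wave at most $C\eps\cW$. A rarefaction contributes at most $C(1+t)^{-3/2}\|\phi\|^2$, by \eqref{eq:rar}. The part with $\phi_x$ is at most
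\[
C(1+t)^{-1/2}\|\phi\|^{3/2}\|\phi_x\|^{3/2}\le C\cD+C(1+t)^{-2}\|\phi\|^6 .
\]

Since $|\phi|^2\le C(|\psi|^2+(\Delta p)^2+(\Delta u_1)^2)$, the lemma follows from \eqref{eq:Wb} with a small fixed $\eta$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:main}}]
Integrating Lemma \ref{lem:H} in time gives
\[
\sup_{t\le T}\|\phi\|^2+\int_0^T\cD\,dt\le C\|g(0)\|^2+\int_0^T\bigl(o(1)\cA+C\|R\|^2+Cn\bigr)dt .
\]
Insert this into Lemmas \ref{lem:W} and \ref{lem:r}, and use \eqref{eq:R}. We obtain
\[
\sup_{t\le T}\|g\|^2+\int_0^T\cA\,dt\le C_0\Bigl(\|g(0)\|^2+\int_0^Tn\,dt\Bigr)+\bigl(Ck_0^2+C_0\,o(1)\bigr)\int_0^T\cA\,dt .
\]
The last integral is finite by Lemma \ref{lem:loc}, and $C$ does not depend on $k_0$. Choose first $k_0$ and then $\eps$ so that its coefficient is at most $1/2$. This proves \eqref{eq:apriori}.
\end{proof}

\section{Application: the collision of two shocks}\label{sec:9}

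Now let $U_0^E$ equal $U_-$ for $x<0$, $U_m$ for $0<x<1$, and $U_+$ for $x>1$. Suppose that the first jump is an admissible $3$-shock and the second an admissible $1$-shock. Denote their strengths by $\delta_3,\delta_1>0$, and put $\delta=\delta_1+\delta_3$. The Euler solution $U^E$ consists of these two shocks until they meet. Afterwards it is the Riemann solution for $(U_-,U_+)$ centered at the meeting point.

\begin{theorem}\label{thm:coll}
Let $\delta$ and $\eps_1$ be small, depending only on $U_+$. Let $0<\kappa\le1$, and let $f_0^\kappa\ge0$ satisfy \eqref{eq:data} with this $U_0^E$. Then \eqref{eq:B} has a global nonnegative solution, and
\[
\int_\R\bigl|f^\kappa-M[U^E]\bigr|_\#^2(t,x)\,dx\le C'\sqrt{\kappa(1+t)}\qquad(t\ge0),
\]
where $C'$ is independent of $\kappa$ and $t$.
\end{theorem}

\begin{proof}
After rescaling, the initial jumps lie at $0$ and at $N\sim1/\kappa$. The Euler shocks meet at a point $(t_1,x_1)$ with $t_1\sim N$. Center the two profiles at
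\[
y_3(t)=\sigma_3t+X_3(t),\qquad y_1(t)=y(0,N)+\sigma_1t+X_1(t),
\]
and take $\bar U=U_1+U_3-U_m$. Then $\|g(0)\|^2\le C(\eps_1^2+\delta)$.

Under \eqref{eq:boot}, the distance $\tau=y_1-y_3$ satisfies $\dot\tau\le-2$. While $\tau\ge0$, split the line at the midpoint of the two shocks. This proves Lemma \ref{lem:int} with $e^{-c\delta_i\tau(t)}$ in place of $e^{-c\delta_it}$ in $n$. We still have $\int n\,dt\le C\delta^{2/3}$. Sections \ref{sec:6}--\ref{sec:8} use the positions of the shocks only through that lemma. So Proposition \ref{prop:main} and the continuation argument apply up to the time $T_*\le CN$ at which $\tau=0$. In particular, \eqref{eq:glob} holds on $[0,T_*]$.

At time $T_*$, both profiles are centered at one point $x_*$. Hence $\bar h(T_*)$ is within $C\sqrt\delta$, in $L^2$, of the Riemann datum $(U_-,U_+)$ placed at $x_*$. Thus $h(T_*)$ satisfies \eqref{eq:data} for that datum, with $CE_0$ in place of $\eps_1^2$. Theorem \ref{thm:main} continues the solution globally. Its squared $L^2$ distance to the Riemann solution issuing from $(T_*,x_*)$ is at most $C(1+\sqrt t)$.

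It remains to compare with $U^E$. By \eqref{eq:X}, $|X_j|\le C'\sqrt N$ on $[0,T_*]$. By \eqref{eq:data}, the initial mass between the two jumps differs from that of $U_0^E$ by at most $C\sqrt N$. Hence $|T_*-t_1|\le C'\sqrt N$.

For $t\le\min(T_*,t_1)$, the proofs of \eqref{eq:L1}--\eqref{eq:disp} apply with $1+t$ replaced by a large multiple of $N$. They bound the displacement $\mathsf d$ and the squared error by $C'\sqrt N$. It follows that $|x_*-x_1|\le C'\sqrt N$.

For $t_1\le t\le T_*$, both $\bar U$ and $U^E$ are within $C'\sqrt N$ in $L^1_x$ of the Riemann datum placed at $x_1$. For $t\ge T_*$, the Riemann solution issuing from $(T_*,x_*)$ is within $C'\sqrt N$ of $U^E$ in $L^1_x$. Indeed, these solutions have bounded variation in $x$ and are Lipschitz in time with respect to the $L^1$ distance. So the squared error is at most $C'(\sqrt N+\sqrt t)$ at all times. Undoing the scaling finishes the proof.
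\end{proof}

\appendix
\section{Appendix}

\subsection{Properties of the collision operator}\label{app:coll}
We use the following classical facts; see \cite[Chapter 3]{Gl}. The operator $L$ is symmetric and satisfies the first inequality of \eqref{eq:coer}. It has the form $L=\nu-\mathsf k$, where $\mathsf k$ is an integral operator. The gain and loss parts of its kernel are both bounded by $\bar{\mathsf k}(\xi-\xi_*)$, where
\[
\bar{\mathsf k}(\zeta)=C|\zeta|^{-1}e^{-|\zeta|^2/10},\qquad \bar{\mathsf k}\in L^1\cap L^2 .
\]

Let $\Gamma^\sharp$ be the sum of the gain and loss parts of $\Gamma$, both taken with a plus sign. Then $|\Gamma(h,h')|\le\Gamma^\sharp(|h|,|h'|)$, and
\begin{equation}\label{eq:Gs}
|\nu^{-1}\Gamma^\sharp(h,h')|_2\le C|h|_2|h'|_2,\qquad |\Gamma^\sharp(h,h')|_{1/\nu}\le C\bigl(|h|_\nu|h'|_2+|h|_2|h'|_\nu\bigr).
\end{equation}
Indeed, a loss term is at most $C\nu|h||h'|_2$, or the same with $h$ and $h'$ exchanged. By the Cauchy--Schwarz inequality, the square of a gain term is at most
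\[
C\nu(\xi)^2\iint h(\xi')^2h'(\xi_*')^2\,d\Omega\,d\xi_* .
\]
One then changes variables to the post-collisional velocities $(\xi',\xi_*')$ and uses $\nu(\xi)\le C(\nu(\xi')+\nu(\xi_*'))$.

\subsection{Local existence}
Let $h^\circ=\cM(U^\circ(x))$, where $U^\circ=O(\delta)$ is smooth and equals $U_\pm$ for $\pm x\ge1$. Put
\[
\cT F(t,x,\xi)=\int_0^te^{-\nu\tau/2}F(t-\tau,x-\xi_1\tau,\xi)\,d\tau .
\]
By \eqref{eq:Gs},
\begin{equation}\label{eq:T}
\|\cT(\bar{\mathsf k}*h)\|_{*,T}\le C\min(T,1)\|h\|_{*,T},\qquad \|\cT\Gamma^\sharp(h,h')\|_{*,T}\le C\|h\|_{*,T}\|h'\|_{*,T}.
\end{equation}

\begin{lemma}\label{lem:loc}
There are $T_0,\eps_2>0$ with the following property. Suppose that $f_0\ge0$, $\delta\le\eps_2$, $\|h_0\|_*\le\eps_2$ and $\|h_0-h^\circ\|<\infty$. Then \eqref{eq:h} has a unique mild solution on $[0,T_0]$ with $\|h\|_{*,T_0}\le2\eps_2$. It satisfies $\|h\|_{*,T_0}\le2\|h_0\|_*$ and $f\ge0$. Moreover, $h-h^\circ$ is continuous in time in $\|\cdot\|$ and square integrable in time in $\|\cdot\|_\nu$.
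\end{lemma}

\begin{proof}
Consider the iteration
\[
(\partial_t+\xi_1\partial_x+\nu)h^{i+1}=\mathsf kh^i+\Gamma(h^i,h^i),\qquad h^{i+1}(0)=h_0,\qquad h^0=h^\circ .
\]
By \eqref{eq:T}, it is a contraction in $\|\cdot\|_{*,T_0}$ on a small ball. This gives existence, uniqueness and the bound.

The function $d^i=h^i-h^\circ$ satisfies
\[
(\partial_t+\xi_1\partial_x+\nu)d^{i+1}=\mathsf kd^i+\Gamma(2h^\circ+d^i,d^i)-\xi_1h^\circ_x .
\]
Let $\mathcal X(d)^2=\sup_t\|d\|^2+\int_0^{T_0}\|d\|_\nu^2dt$. The energy estimate and \eqref{eq:Gs} give
\[
\mathcal X(d^{i+1})\le C\bigl(\sqrt{T_0}+\eps_2\bigr)\mathcal X(d^i)+C\bigl(\|h_0-h^\circ\|+\delta\bigr).
\]
So $\mathcal X(h-h^\circ)<\infty$. Continuity in time follows from the linear equation satisfied by $h-h^\circ$.

Finally, let $f_-$ be the negative part of $f$, and put $h_-=M_\#^{-1/2}f_-\le|h|$. The collision frequency of $f$ is at least $\nu/2$. Writing \eqref{eq:B} in gain--loss form, we get
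\[
h_-\le C\cT\bigl(\bar{\mathsf k}*h_-+\Gamma^\sharp(|h|,h_-)\bigr).
\]
By \eqref{eq:T}, $h_-=0$.
\end{proof}

\subsection{The pointwise bound}
Fix $\vartheta_0>0$ with $\vartheta_0(1+|\xi_1|)\le\nu/2$. For $0\le\vartheta\le\vartheta_0$ and any $(t_0,x_0)$, put
\[
\mathsf w=e^{-\vartheta(|t-t_0|+|x-x_0|)} .
\]

\begin{lemma}\label{lem:sup}
Let $h$ solve \eqref{eq:h} on $[0,T]$, and let $h_*=\cM(U_0)$ be a constant equilibrium. If $\|h\|_{*,T}+|U_0|$ is small, then $d=\mathsf w\,|h-h_*|$, extended by zero to $t<0$, satisfies
\[
\|d\|_{*,T}\le C\|d(0)\|_*+CN_*,\qquad N_*=\sup_{t\le T}\Bigl(\int_{t-1}^t\|d(\tau)\|_{\rm ul}^4\,d\tau\Bigr)^{1/4}.
\]
The constant $C$ is independent of $T$, $\vartheta$, $t_0$ and $x_0$.
\end{lemma}

\begin{proof}
The function $h-h_*$ solves
\[
(\partial_t+\xi_1\partial_x+\nu)(h-h_*)=\mathsf k(h-h_*)+\Gamma(h+h_*,h-h_*).
\]
Along a characteristic, $\mathsf w$ changes by a factor at most $e^{\nu\tau/2}$ in time $\tau$. With $\cT_1F=\cT(\bar{\mathsf k}*F)$, Duhamel's formula therefore gives
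\[
d\le F_0+\cT_1d,\qquad F_0=d(0,x-\xi_1t,\xi)+\cT\Gamma^\sharp(|h|+|h_*|,d).
\]
Hence $d\le(1+\cT_1+\cT_1^2)F_0+\cT_1^3d$. By \eqref{eq:T}, the first term has norm at most $C\|d(0)\|_*+\frac12\|d\|_{*,T}$.

For the second term, note that $\bar{\mathsf k}*d\le C|d|_2$ and $\iint\bar{\mathsf k}(\zeta)\,d\zeta_2\,d\zeta_3\le Ce^{-\zeta_1^2/10}$. Therefore
\begin{align*}
\bar{\mathsf k}*\cT_1d&\le C\int_0^te^{-c\tau}\int_\R e^{-(\xi_1-\zeta)^2/10}\,|d(t-\tau,x-\zeta\tau)|_2\,d\zeta\,d\tau\\
&\le C\int_0^te^{-c\tau}(1+\tau^{-1/2})\|d(t-\tau)\|_{\rm ul}\,d\tau\le CN_* .
\end{align*}
Here we used the Cauchy--Schwarz inequality on unit intervals in $\zeta$, and then H\"older's inequality in $\tau$. It follows that $\cT_1^2d\le CN_*\nu^{-1}$ and $\cT_1^3d\le CN_*\nu^{-2}$. Since $\nu^{-2}\in L^2(\R^3)$, the lemma is proved.
\end{proof}

\subsection{Proof of Lemma \ref{lem:shock}}\label{app:shock}
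We use \cite[Theorem 1.1]{MZ}. Fix a reference state $U_0$ and $\eta>0$. Every standing admissible shock of strength $\epsilon$, with end states $U^\pm$ close enough to $U_0$, has a Boltzmann profile $\bar f$ such that
\[
|\partial_x^k(\bar f-M[U^\pm])|\le C_k\epsilon^{k+1}e^{-c_k\epsilon|x|}M[U_0]^{1-\eta}\qquad(\pm x\ge0,\ k\ge0).
\]
Take $\eta=1/4$ and a sonic state $U_0$, and make a Galilean transformation. We obtain a solution $H=\cM(U)+G$, $PG=0$, of
\[
(\xi_1-s)H_x+L_UG=\Gamma(G,G),
\]
where $s$ is the Eulerian shock speed. With $\omega_j=\delta_j^2e^{-c\delta_j|x|}$, it satisfies
\[
|G|_\nu\le C\delta_j,\qquad |H_x|_\nu\le C\omega_j,\qquad |H_{xx}|_\nu\le C\delta_j\omega_j .
\]
Inverting $L_U$ in the equation and in its derivative gives $|G|_\nu\le C\omega_j$ and $|G_x|_\nu\le C\delta_j\omega_j$. In the mass coordinate of the profile, $dy/dx=1+O(\delta)$ and $\cK(H)=0$. This proves \eqref{eq:maj}.

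The macroscopic part of the equation is
\begin{equation}\label{eq:RH}
F(U)-F(U^-)-s(U-U^-)=-P\xi_1G .
\end{equation}
Apply $\mathsf B$ to the equation. Since $L_U=L+O(\delta)$ and $\cM'(U)=I+O(\delta)$, we get
\[
-P\xi_1G=D_0U_x+O(\delta\delta_j^2).
\]
Let $\lambda$ be the $j$th acoustic eigenvalue of $F'(U^-)$, so that $\lambda-s=O(\delta_j)$. Let $e$ and $l$ be right and left eigenvectors with $\ip le=1$, both equal to $e_j+O(\delta)$. Put $\alpha=\ip l{U-U^-}$. Differentiating \eqref{eq:RH} gives $(F'(U^-)-\lambda)U_x=O(\delta_j\omega_j)$. Hence
\begin{equation}\label{eq:Ux}
U_x=\alpha_xe+O(\delta_j\omega_j),\qquad U-U^-=\alpha e+O(\delta_j^2).
\end{equation}
Pairing \eqref{eq:RH} with $l$, we find
\[
d_j\alpha_x=(\lambda-s)\alpha+\tfrac\gamma2\alpha^2+O(\delta\delta_j^2).
\]
The velocity decreases across an admissible shock, so $\alpha_+:=\alpha(+\infty)=-\delta_j(1+O(\delta))$. Letting $x\to+\infty$ gives $\lambda-s=-\frac\gamma2\alpha_++O(\delta\delta_j)$. Therefore $z=\alpha/\alpha_+$ satisfies
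\[
z_y=\beta_j\bigl(z(1-z)+O(\delta)\bigr).
\]
Translate the profile by $O(1/\delta_j)$ so that $z(0)=1/2$; the previous bounds are preserved. Gronwall's inequality gives $|z_y-\varsigma_j'|\le C\delta\delta_je^{C\delta_j|y|}$. On the other hand, $|z_y|+\varsigma_j'\le C\delta_je^{-c\delta_j|y|}$. A weighted geometric mean of the two bounds gives, for some $b>0$,
\[
|z_y-\varsigma_j'|\le C\delta^b\delta_je^{-c\delta_j|y|/2}.
\]
Together with \eqref{eq:Ux}, this proves \eqref{eq:burg} after decreasing $c$. \qed

\end{document}
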